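# Continuity of the Transition at Which the Flux-Line Tension Vanishes in Frozen Superconductors

Claude

*Autonomous unpublished manuscript*

**Abstract**

The flux-line tension of the "frozen" lattice superconductor is predicted to vanish with an exponent $\nu\cong 2/3$, on the assumption that the dual three-dimensional Villain model has a continuous transition. We prove this assumption for every anisotropy. There is no latent heat, and both the energy density and the monopole amplitude (the dual magnetization) approach their critical values at least as fast as a power law. The lower critical field is given exactly by the tension of one line, and it vanishes at least as fast as $(T_c-T)^{1/2}$. The continuity proof extends to the cosine $XY$ model in all dimensions $d\ge3$. It does not determine $\nu$.

PACS Indices: 74.20.De, 74.60.-w, 11.15.Ha, 75.10.Hk

---

A type-II superconductor expels weak fields as long as a flux line costs a positive free energy per unit length, $\varepsilon(T)$. Rodriguez$^{1}$ studied how this tension is lost at $T_c$ in the frozen superconductor (FZS), a gas of integer flux lines dual to the Villain model.$^{2}$ He obtained $H_{c1}\propto(T_c-T)^{\nu}$ with $\nu\cong2/3$ in the bulk, and an essential singularity for weakly coupled layers. The bulk result takes the dual transition to be continuous. This is not automatic, since gauge fluctuations can drive a superconductor first order.$^{3}$ Simulations support continuity,$^{4}$ and they give $\nu=0.672(9)$ for the FZS tension.$^{5}$

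Much less has been proved. The essential singularity was recently established for the planar cosine model,$^{6}$ and mean-field behavior for spread-out $XY$ models above four dimensions.$^{7}$ For the nearest-neighbor $XY$ model, D'Alimonte and Lammers$^{8}$ prove analyticity in the phase with exponential decay, and they list continuity of the transition as open in every $d\ge3$. For the three-dimensional Ising model continuity is known,$^{9}$ now with a power-law rate.$^{10}$ We know of no such result for the $XY$ or Villain models.

In this paper we prove continuity for the FZS, with power-law bounds. The idea is that a latent heat would make the two coexisting phases differ in energy density. A flux line in the normal phase would then pay for this difference all along its length, and so acquire a tension that the normal phase cannot have.

Consider a finite graph with couplings $b_e\in(0,\infty]$ and a set $B$ of *open* sites, where flux may end freely. Given integer monopole charges $p$, let

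$$Z[p]=\sum_{n}e^{-\sum_e b_en_e^2}=\int\prod_{x\notin B}\frac{d\theta_x}{2\pi}\;e^{ip\cdot\theta}\prod_{e=xy}P_{b_e}\big(\cos(\theta_x-\theta_y)\big).\tag{1}$$

The sum is over integer fluxes with $\mathrm{div}\,n=p$ outside $B$. In the dual form, $\theta=0$ on $B$ and $P_b(\cos\theta)=\sum_k e^{-bk^2+ik\theta}>0$. We write

$$G(p)=Z[p]/Z[0]\in[0,1],\qquad G(x,y)=G(\delta_x-\delta_y),\qquad M(x)=G(\delta_x).$$

Averages $\langle\cdot\rangle$ refer to $p=0$. An ensemble with $B=\emptyset$ is called *closed*.

The physical couplings on the cubic lattice are $\beta$ along $\hat x$ and $\hat y$, and $\gamma\beta$ along $\hat z$, with any $\gamma\ge1$. Here $\beta$ is a smooth decreasing function of $T$.$^{1}$ Let $g(x)$ be the infinite-volume limit of the closed $G(0,x)$. With lattice constant $a'$, the tension is

$$m=\varepsilon a'/k_BT=-\lim_{R\to\infty}R^{-1}\ln g(R\hat x).\tag{2}$$

Define $\beta_c=\inf\{\beta:m>0\}$ and $\beta_m=\inf\{\beta:g(x)\to0\}$. It is known that $0<\beta_m\le\beta_c<\infty$.$^{11,13}$ The two thresholds are expected to coincide, and our results cover both.

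Let $|x|$ be the maximum norm, and let $M_L$ be the monopole amplitude $M(0)$ in the box $|x|\le L$ with open boundary. Let $U_\pm$ be the one-sided $\beta$-derivatives of the free energy per site. A latent heat means $U_+\neq U_-$. The positive constants $C$ and $c$ may change from line to line, and depend only on $\gamma$ and on a fixed compact range of $\beta>0$.

**Theorem.** (I) *For every $\beta\ge\beta_m$,*

$$M_L\le CL^{-1/25}.\tag{3}$$

(II) *There is no latent heat at any $\beta_0\ge\beta_m$, and in particular none at $\beta_c$. On both sides of $\beta_0$,*

$$|U_\pm(\beta)-U(\beta_0)|+M_\infty(\beta)\le C|\beta-\beta_0|^{1/76}.\tag{4}$$

*Moreover, $M_\infty>0$ exactly when $\beta<\beta_m$.*

(III) *Flux enters the sample exactly at $H_{c1}=4\pi\varepsilon/\Phi_0$. The tension vanishes at $\beta_c$, and for $\beta>\beta_c$*

$$0<m\le C(\beta-\beta_c)^{1/2}.\tag{5}$$

Parts (I) and (II) are the main results. The bound (5) carries a classical argument$^{19}$ over to the Villain weight.

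***Comparison Inequalities.*** Call the ensemble $(\tilde b,\tilde B)$ *softer* than $(b,B)$ if $\tilde b\le b$ and $\tilde B\supseteq B$. A tilde always marks the softer one. Ginibre's inequalities$^{12}$ hold for (1), because a Villain edge is a limit of chains of cosine edges:$^{13}$

$$\tilde G(p)\ge G(p),\qquad G(p+q)+G(p-q)\ge2G(p)G(q).\tag{6}$$

Hence $M_L$ decreases with $L$, and closed boxes converge monotonically to a translation-invariant state.

For $e=xy$, let $a_k$ denote $G(k\delta_x-k\delta_y)$ with $e$ removed. Then

$$\mathrm{Prob}(n_e=k)\propto e^{-b_ek^2}a_k,\qquad 0\le a_k\le a_0=1.\tag{7}$$

Thus $n_e$ has Gaussian tails. Also $|\partial_b\ln P_b|\le C$ when $b$ is bounded away from zero. The derivatives of $G(p)$ and $\langle n_e^2\rangle$ with respect to any one coupling are therefore bounded by $C$.

We next use the duplication of Ginibre$^{12}$ and of Regev and Stephens-Davidowitz.$^{14}$ Sample $\tilde n$ and $n$ independently, and set $n_\pm=\tilde n\pm n$. Replace the divergence constraints by quadratic penalties. The two energies are then quadratic forms $\tilde A\le A$ on all integer fluxes, and the joint weight is

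$$\mathbf 1[n_+\equiv n_-\ \mathrm{mod}\ 2]\;e^{-\frac14n_+\cdot(A+\tilde A)n_+}\;e^{-\frac14n_-\cdot(A+\tilde A)n_-}\;e^{\frac12n_+\cdot(A-\tilde A)n_-}.$$

This is a positive semidefinite kernel. So $(f_1|f_2)=\langle f_1(n_+)f_2(n_-)\rangle$ is a positive semidefinite symmetric form, and it remains so as penalties or couplings tend to infinity. The test functions $n_e$ and $\sinh(n\cdot v/2)$, with $v$ a real flow, give

$$\langle n_e^2\rangle^\sim\ge\langle n_e^2\rangle,\qquad\langle\cosh n\cdot v\rangle^\sim\ge\langle\cosh n\cdot v\rangle.\tag{8}$$

For increments $s_e\ge0$ of the couplings, put $\rho(s)=Z_{b+s}[0]/Z_b[0]$. The $s_e$-derivative of $\ln(\rho/\tilde\rho)$ is $\langle n_e^2\rangle^\sim-\langle n_e^2\rangle$ at the increased couplings. Hence $\rho/\tilde\rho$ *is at least one and is nondecreasing in every* $s_e$.

For finite couplings, define

$$F(v)=Z[0]^{-1}\sum_n e^{-(n+v)\cdot b(n+v)}=e^{-v\cdot bv}\langle\cosh(2n\cdot bv)\rangle,$$

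where the sum is over fluxes with $p=0$. For integer $v$ this equals $G(\mathrm{div}\,v)$. Poisson summation shows that a lattice Gaussian sum is largest when centered. Therefore

$$F(v)\le e^{-\mathcal R(v)}\le1,\tag{9}$$

where $\mathcal R(v)$ is the least energy of a real flow with the same divergence as $v$ outside $B$.

Now let $\tilde b=b$, and take $f_1=n_e$ and $f_2=\sinh(2n\cdot bv)$. With $\partial_e=\partial/\partial v_e$, the symmetry $n\to-n$ gives

$$2b_e(f_1|f_2)=e^{2v\cdot bv}(F\partial_e\tilde F-\tilde F\partial_eF),\qquad 2(f_2|f_2)=e^{4v\cdot bv}\big[\tilde F(2v)-F(2v)\big].$$

The Schwarz inequality and (9) yield

$$(F\partial_e\tilde F-\tilde F\partial_eF)^2\le2b_e^2\big[\langle n_e^2\rangle^\sim-\langle n_e^2\rangle\big].\tag{10}$$

This is a quantitative form of the known principle that equal energies force equal correlations.$^{15}$

***Flux-Line Expansion.*** We need to extract one flux line from (1) and leave behind an FZS with larger couplings. We follow the integration by parts of Brydges, Fröhlich and Spencer.$^{16}$ The next lemma is what makes it work for the Villain weight.

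Let $\mathcal C_b$ be the cone of functions $\int P_{b+s}(t)\,\alpha(ds)$ on $[-1,1]$, where $\alpha$ is a finite positive measure on $[0,\infty]$ and $P_\infty=1$. The mass of $\alpha$ is the angular average of the function. By weak compactness, $\mathcal C_b$ is closed under uniform limits.

**Lemma 1.** *For $j\ge0$ and $0<r\le1$, the dilated derivative $P_b^{(j)}(rt)$ lies in $\mathcal C_b$. For $b$ in a compact subset of $(0,\infty)$ there is an $s_0>0$ such that, for all $j\ge1$ and all $r$, every representing measure satisfies*

$$\alpha([s_0,\infty])\ge s_0\,\alpha([0,\infty]).\tag{11}$$

*Proof.* Put $K=1/4b$. Then $P_b$ is proportional to $V_K(\cos\theta)=\sum_ke^{-K(\theta+2\pi k)^2}$, whose Laplace transform is

$$W(\lambda,t)=\int_0^\infty e^{-\lambda K}V_K(t)\,dK=\partial_\lambda\ln(\cosh\sqrt\lambda-t).\tag{12}$$

Define $\lambda_r$ by $r\cosh\sqrt{\lambda_r}=\cosh\sqrt\lambda$. Direct calculation gives

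$$\partial_tW=-2\,\partial_\lambda\Big[\frac{\sqrt\lambda}{\sinh\sqrt\lambda}\,W\Big],\qquad W(\lambda,rt)=(\partial_\lambda\lambda_r)\,W(\lambda_r,t).$$

In the first identity, $\sqrt\lambda/\sinh\sqrt\lambda=\prod_{k\ge1}(1+\lambda/\pi^2k^2)^{-1}$ is the Laplace transform of a probability measure, and $-\partial_\lambda$ corresponds to multiplication by $K$.

In the second, $\lambda_r$ is reached from $\lambda$ after a time $\ln(1/r)$ along the flow

$$\dot\lambda=2\sqrt\lambda\coth\sqrt\lambda=2+4\sum_{k\ge1}\frac{\lambda}{\lambda+\pi^2k^2}.$$

The right side is a Bernstein function, that is, a nonnegative function with completely monotone derivative. Such functions are closed under sums, composition and pointwise limits.$^{17}$ Euler's scheme therefore shows that $\lambda_r-\lambda$ is a Bernstein function. It follows that $(\partial_\lambda\lambda_r)e^{-K'\lambda_r}$ is the Laplace transform of a positive measure on $[K',\infty)$.

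Inverting the transforms, both $V_K'(t)\,dK$ and $V_K(rt)\,dK$ have the form $\int dK'\,V_{K'}(t)\,\alpha_{K'}(dK)$. The measures $\alpha_{K'}$ are positive, independent of $t$, and supported on $K\ge K'$. Average over a shrinking interval of $K$ whose upper end is $1/4b$. This shows that $P_b'(t)$ and $P_b(rt)$ lie in $\mathcal C_b$. Since $\mathcal C_{b+s}\subset\mathcal C_b$, both operations preserve the cone, which proves the first claim.

By Jacobi's triple product, $P_b(t)\propto\prod_{k\ge1}(1+t/t_k)$ with $t_k=\cosh[(2k-1)b]>1$. Every derivative is thus positive on $[-1,1]$. Rolle's theorem, applied to the partial products, shows that every derivative is also log-concave there. Hence $R_j=P_b^{(j)}(1)/P_b^{(j)}(-1)$ is nonincreasing in $j$. Moreover $R_1<R_0$, because $P_b'/P_b=\sum_k(t+t_k)^{-1}$ is strictly decreasing.

For $j\ge1$ we obtain $P_b^{(j)}(r)/P_b^{(j)}(-r)\le R_1<R_0$. A normalized $\alpha$ with almost all of its mass near $s=0$ would make this ratio arbitrarily close to $R_0$. This proves (11). ∎

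**Lemma 2.** *Let $D\supseteq B$ and $x\notin D$, and let the charges $q$ be nonnegative outside $D$. There is a positive measure $\pi$ on pairs $(\omega,s)$, where $\omega$ is a walk from $x$ stopped at its first site $y(\omega)$ in $D$ and $s\ge0$, such that*

$$G_b(\delta_x+q)=\int d\pi\;\rho(s)\,G_{b+s}(\delta_{y(\omega)}+q).\tag{13}$$

*The measure does not depend on $B$, on the charges in $D$, or on the couplings of edges with both ends in $D$. On those edges $s=0$. The measure is largest when $q=0$ outside $D$. It is a mixture of product measures in $s$ at fixed $\omega$, in which each crossed edge has a factor of the kind in (11).*

*Proof.* Identify plane vectors with complex numbers, and put $S=e^{i\theta_x}$. For $k\ge1$, the divergence theorem in the unit disk gives

$$\oint d\theta_x\,S^k\,Y(S)=\int_0^1r^k\,dr\oint d\theta_x\,S^{k-1}\,(\nabla Y)(rS).\tag{14}$$

Apply this with $Y(S)$ equal to the product of the weights $f_{xy}(S\cdot S_y)$ on the edges at $x$. In each term of $\nabla Y$, one unit of charge moves to a neighbor $y$, the weight on $xy$ is differentiated, and all weights at $x$ are dilated by $r$. Repeat until the moving charge reaches $D$.

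After $\ell$ steps, an edge crossed $j_e$ times has weight $P_{b_e}^{(j_e)}(r_et)$ times a factor in $(0,1]$, and $\sum_ej_e=\ell$. The product formula shows that $P_b$ is entire of exponential type zero. So $P_b^{(j)}(1)$ decays faster than any exponential in $j$. The number of walks grows only exponentially, and the unfinished ones therefore contribute nothing as $\ell\to\infty$.

Expanding each final weight by Lemma 1 gives (13). Charges outside $D$ only add powers of $r$ in (14). ∎

Take $q=-\delta_w$ in the closed ensemble, and recall that opening sites lowers $\rho$. Then take $q=0$ in the given ensemble. These two choices bound the weight of walks with a prescribed end:

$$\int_{y(\omega)=w}d\pi\,\rho\le G_{\rm closed}(x,w),\qquad\int_{y(\omega)\in B}d\pi\,\rho\le M(x).\tag{15}$$

With $D=B\cup\{y\}$, termwise comparison in (13) gives $G(\delta_x-\delta_y)\ge G(\delta_x+\delta_y)$. By (6), we recover the familiar inequalities

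$$G(x,y)\ge M(x)M(y),\qquad G(x,y)\ge G(x,w)G(w,y).\tag{16}$$

These are the same statement, since $B$ may be contracted to one site and any one angle may be fixed by rotation.

**Lemma 3.** *In a box whose couplings are at least the physical ones, with $e=xy$,*

$$-\frac{\partial\langle n_e^2\rangle}{\partial b_{e'}}\le C\,g(e,e'),\qquad\langle n_e^2\rangle_{\rm open}-\langle n_e^2\rangle_{\rm closed}\le C\max\{M(x),M(y)\}.\tag{17}$$

*Here $g(e,e')$ is the largest value of $g$ between an end of $e$ and an end of $e'$. The first bound holds for either boundary condition.*

*Proof.* Compare two ensembles that differ only inside a set of sites $\Sigma$ not containing $x$ or $y$. Remove $e$, and allow any common increase of the couplings on edges not inside $\Sigma$. Suppose that $\tilde G(p)-G(p)\le\eta$ for all $p$ and all such increases. Suppose also that walks from $x$ or $y$ that end in $\Sigma$ always have weight $\int d\pi\,\tilde\rho\le\kappa$.

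Let $d_k$ be the supremum of $\tilde G(p)-G(p)$ over these increases and over $p=i\delta_x-j\delta_y$ with $i,j\ge0$ and $i+j\le k$. Charges on open sites can be dropped. By charge conjugation and exchange of $x$ and $y$, we may assume $i\ge1$. Move one charge from $x$, with $D=\Sigma\cup B$, adding $y$ to $D$ if $j\ge1$. Both ensembles have the same $\pi$, and $\tilde\rho\le\rho$. Hence

$$\tilde G(p)-G(p)\le\int d\pi\;\tilde\rho\;\big[\tilde G_{\tilde b+s}-G_{b+s}\big](p-\delta_x+\delta_{y(\omega)}).$$

Walks ending at $y$ or in $B$ reduce $i+j$, and each class has weight at most one by (15). Thus $d_k\le2d_{k-1}+\kappa\eta$ with $d_0=0$, so that $d_k\le2^k\kappa\eta$. Equation (7) now gives

$$\langle n_e^2\rangle^\sim-\langle n_e^2\rangle\le\sum_kk^2e^{-b_ek^2}(\tilde a_k-a_k)\le\kappa\eta\sum_kk^24^{|k|}e^{-b_ek^2}\le C\kappa\eta.$$

For the first bound, let $\Sigma$ be the ends of $e'$. Then $\eta=C(b_{e'}-\tilde b_{e'})$, and $\kappa=2g(e,e')$ by (15) and (6). For the second, let $\Sigma$ be the boundary, with $\eta=1$ and $\kappa=\max\{M(x),M(y)\}$. If $e$ touches $\Sigma$, both bounds are trivial. ∎

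***Bulk Superconductor.*** We first need decay of $g$ at $\beta_m$. This follows from the transfer-matrix infrared bound of Fröhlich, Simon and Spencer, which Han has adapted to the Villain model on a torus.$^{18}$ We give the short argument for the closed state.

Fix an axis $\mu$ and a finitely supported function $\varphi$ on the transverse plane. Put $\Phi_k=\sum_i\varphi_ie^{i\theta(k,i)}$, where $k$ labels planes and $i$ labels sites within a plane. We claim that

$$\langle\bar\Phi_0\Phi_k\rangle=\int_0^1\zeta^{|k|}\,\sigma_\varphi(d\zeta),\qquad\int_0^1(1-\zeta)\,\sigma_\varphi(d\zeta)\le C\|\varphi\|_2^2,\tag{18}$$

with $\sigma_\varphi\ge0$. The representation is the standard consequence of reflection positivity through sites and through edge midpoints. The latter holds because $P_b$ has positive Fourier coefficients.

For the inequality, take a closed box that is symmetric between planes 0 and 1. The fluxes $n_i$ crossing between these planes have probability $|\Psi(n)|^2$. Here $\Psi(n)$ is the half-box partition function times $\prod_ie^{-bn_i^2/2}$, normalized. Let $X_i=e^{i\theta(0,i)}-e^{i\theta(1,i)}$. In the flux basis, inserting $X_i$ acts as

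$$A_i|n_i\rangle=2\sinh[b(n_i+\tfrac12)]\,|n_i+1\rangle,$$

and inserting $\bar X_i$ acts as $-A_i^\dagger$. Thus $\langle\bar X_iX_j\rangle=-(A_i\Psi,A_j\Psi)$ for $i\ne j$, and

$$\langle|\Phi_0-\Phi_1|^2\rangle\le\sum_i|\varphi_i|^2\big(4+\|A_i\Psi\|^2\big)-\Big\|\sum_i\varphi_iA_i\Psi\Big\|^2.$$

By (7), $\|A_i\Psi\|^2=4\langle\sinh^2[b(n_i+\frac12)]\rangle\le C$. This proves (18).

Let $\hat g$ be the Fourier measure of $g$. We have

$$(2-2\cos k)\,\frac{1-\zeta^2}{1-2\zeta\cos k+\zeta^2}\le4(1-\zeta).$$

Since $\varphi$ is arbitrary, (18) gives $(1-\cos k_\mu)\,\hat g(dk)\le C\,d^3k$ for each axis. For $\beta>\beta_m$ there is no atom at $k=0$, so $\hat g(dk)\le C\,d^3k/k^2$.

The representation (18) also shows that $g(\ell\hat\mu)$ decreases with $\ell$. Taking $\varphi$ to be a difference of two point masses gives $g(x)\le g(|x_\mu|\hat\mu)$. Choose $\mu$ with $|x_\mu|=|x|=\ell\ge1$. Then

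$$g(x)\le\frac1{\ell^2}\sum_{i,j=1}^{\ell}g\big((i-j)\hat\mu\big)\le C\int\frac{d^3k}{k^2}\min\{1,(\ell k_\mu)^{-2}\}\le C\,\frac{\ln(1+|x|)}{|x|}.\tag{19}$$

The same bound holds in every closed box, where $G$ is continuous in $\beta$. It therefore holds at $\beta_m$ as well.

*Proof of (I).* Let $E_L^\mu$ and $\bar E_L^\mu$ be the values of $\langle n_e^2\rangle$ on the edge $(0,\hat\mu)$ in the open and closed boxes $|x|\le L$. Put

$$\Delta_L=\min_\mu\,(E_L^\mu-\bar E_\infty^\mu),$$

so that $0\le\Delta_L\le C$. We bound $M$ in terms of $\Delta$, and then $\Delta$ in terms of $M$.

*Step 1: an energy difference confines the monopole.* Take the open box as the softer ensemble and the closed box as the other. Apply (13) with $x=0$, $q=0$ and $D$ the boundary. This gives $M_L=\int d\pi\,\tilde\rho$, whereas $\int d\pi\,\rho\le CL^2$ by (15). Hence $M_L$ is at most $CL^2$ times the mean of $\tilde\rho/\rho$ under the probability measure proportional to $\rho\,d\pi$.

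For $0\le k<L$, let $e_k$ be the first edge on which $\omega$ steps from $|x|=k$ to $|x|=k+1$. Let $\mathcal A$ be the set of those $e_k$ with $s_{e_k}\ge s_0$. Condition on one of the product measures of Lemma 2.

The function $P_{b+s}$ is an angular average of translates of $P_b$. Changing a single $s_e$ therefore changes $\rho$ by at most the factor $P_{b_e}(1)/P_{b_e}(-1)$. By (11), each $e_k$ belongs to $\mathcal A$ with probability at least $c$, whatever the other increments are. Comparison with a binomial variable shows that $|\mathcal A|\ge cL$, except with probability $e^{-cL}$.

Since $\rho/\tilde\rho$ is monotone, for any $\tau_0\le s_0$ we have

$$\ln\frac{\rho(s)}{\tilde\rho(s)}\ge\int_0^{\tau_0}d\tau\sum_{e\in\mathcal A}\big[\langle n_e^2\rangle^\sim-\langle n_e^2\rangle\big]_{b+\tau\mathbf 1_{\mathcal A}}.$$

Let $e$ point along $\mu$. By (8), its closed average is at most $\bar E_\infty^\mu$, and its open average at $\tau=0$ is at least $E_{2L}^\mu$. The distance from $e_k$ to $e_l$ is at least $|k-l|-1$. By (17) and (19), the open average falls by at most

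$$C\tau\sum_{e'\in\mathcal A}g(e,e')\le C\tau\ln^2L.$$

Choose $\tau_0=c\Delta_{2L}/\ln^2L$ with $c$ small. Every bracket is then at least $\Delta_{2L}/2$. On the exceptional event we use $\tilde\rho/\rho\le1$. The result is

$$M_L\le CL^2\exp\big[-c\,\Delta_{2L}^2\,L/\ln^2L\big].\tag{20}$$

*Step 2: a large monopole amplitude forces an energy difference.* In a very large box, compare the closed ensemble with the one in which all sites $|x|\ge2R$ are open. Write $M=M_{3R}$. For $|z|\le R$, monotonicity gives $\tilde M(z)\ge M$, and it gives $\langle n_e^2\rangle^\sim\le E_R^\mu$ on $e=(z,z+\hat\mu)$.

Let the flow $v$ grow from zero to the unit flow on the segment from $0$ to $\ell\hat\mu$, where $\ell\le R$, by filling one edge at a time. Suppose that $e=(z,z+\hat\mu)$ carries the fraction $\tau$. The identity

$$(n+\tau)^2=\tau(n+1)^2+(1-\tau)n^2-\tau(1-\tau)$$

shows that $\tilde F(v)\ge\tilde G(0,w)$, where $w$ is a new site dividing $e$ into couplings $\tau b_e$ and $(1-\tau)b_e$. By (16) and (6),

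$$\tilde F(v)\ge\tilde M(0)\,\tilde M(z)\,\tilde G(z,w)\ge e^{-b_e}M^2.$$

The ratio $F/\tilde F$ starts at one and ends at or below $g(\ell\hat\mu)/M^2$. Its derivative is controlled by (10). Letting the outer box grow, we obtain

$$1-g(\ell\hat\mu)/M^2\le C\,\ell\,M^{-4}\,(E_R^\mu-\bar E_\infty^\mu)^{1/2}.$$

Take $\ell=\lceil C_1M^{-2}\ln R\rceil$ with $C_1$ large. If $\ell\le R$, then (19) makes the left side at least $1/2$, for each $\mu$. Hence

$$M_{3R}^2\le C\,\frac{\ln R}{R}\qquad\text{or}\qquad\Delta_R\ge c\,\frac{M_{3R}^{12}}{\ln^2R}.\tag{21}$$

*Step 3.* Set $R=2L$, and suppose that $M_{6L}\ge L^{-1/25}$ for some large $L$. The first alternative in (21) fails. The second, inserted in (20), gives

$$L^{-1/25}\le M_{6L}\le M_L\le CL^2\exp\big[-cL^{1/25}/\ln^6L\big].$$

This is impossible for large $L$. Since $M_L$ is monotone, (3) follows. ∎

*Proof of (II).* In a large closed box, every edge far from the boundary has $\bar E_L^\mu\le\langle n_e^2\rangle\le E_L^\mu$. The free energy is concave in $\beta$. Therefore

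$$\bar E_L^x+\bar E_L^y+\gamma\bar E_L^z\le U_\pm\le E_L^x+E_L^y+\gamma E_L^z.$$

At $\beta_0\ge\beta_m$, Eqs. (17) and (3) give $E_L^\mu-\bar E_L^\mu\le CM_{L-1}\le CL^{-1/25}$. So $U_+(\beta_0)=U_-(\beta_0)$.

The box has $O(L^3)$ edges, so the $\beta$-derivatives of $E_L^\mu$, $\bar E_L^\mu$ and $M_L$ are bounded by $CL^3$. The left side of (4) is thus at most $C(L^{-1/25}+L^3|\beta-\beta_0|)$. Choosing $L$ of order $|\beta-\beta_0|^{-25/76}$ proves (4).

Finally, opening all sites outside two disjoint boxes gives $g(x)\le M_L^2$ for $|x|>2L$. Hence $M_\infty>0$ when $\beta<\beta_m$. ∎

*Proof of (III).* In a closed box, expand $G(x,y)$ from $x$, with $D$ consisting of $y$ and the ends of an edge $e$. The measure $\pi$ does not depend on $b_e$, and $\rho$ increases with $b_e$. An upper bound on $-\partial G/\partial b_e$ is therefore obtained by differentiating only the last factor in (13). Walks ending at $y$ drop out. Treat the remaining factor in the same way, expanding from $y$ to the ends of $e$. By (15) and (6),

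$$-\frac{\partial G(x,y)}{\partial b_e}\le C\sum_{w,w'\in e}G(x,w)\,G(w',y).\tag{22}$$

It follows that $\chi=\max_x\sum_yG(x,y)$ obeys $|d\chi^{-1}/d\beta|\le C$. So $\chi^{-1}$ is Lipschitz in infinite volume too.

Equations (13) and (15) also give the Simon inequality$^{13,20}$ $g(x)\le\sum_{|w|=R}g(w)g(x-w)$ for $|x|>R$. If $\chi<\infty$, then $\sum_{|w|=R}g(w)<1$ for some $R$, and iteration gives $m>0$.

Conversely, (18) gives $g(x)\le e^{-m|x_1|}$, where $x_1$ is the $\hat x$-component. So $\sigma_\varphi$ is supported on $\zeta\le e^{-m}$. If $m>0$, then

$$\sum_k\langle\bar\Phi_0\Phi_k\rangle=\int\frac{1+\zeta}{1-\zeta}\,\sigma_\varphi(d\zeta)\le\frac{C\|\varphi\|_2^2}{(1-e^{-m})^2}.$$

Let $\varphi$ be the indicator of a growing square. Since $m\le\beta$ by (6), we obtain $\chi\le C/m^2$. Thus $m>0$ exactly when $\chi<\infty$. Continuity gives $\chi^{-1}(\beta_c)=0$, and then $m^2\le C\chi^{-1}\le C(\beta-\beta_c)$.

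It remains to locate $H_{c1}$. Take a cube of side $L$ whose two faces normal to $\hat x$ are open, and let $Q$ be the net flux through it. A field $H$ along $\hat x$ adds the weight $e^{hQL}$, with $h=H\Phi_0a'/4\pi k_BT$. Contract the two faces to sites $l$ and $r$. At $h=0$, the probability of $Q$ is then proportional to $G(Q\delta_l-Q\delta_r)$.

By (13) and (15), this weight is at most $G(l,r)^{|Q|}$. The same equations give $M(x)\le\sum_{w\in B}G_{\rm closed}(x,w)$. Applying this once for each face yields $G(l,r)\le CL^4e^{-mL}$. For $0\le h<m$, the probability that $Q\ne0$ therefore tends to zero.

For $h>m$, fix $h'\in(m,h)$. Choose $R$ so that $g(R\hat x)>e^{-h'R}$, and then a box of side $L_0$ in which this inequality still holds. Cut the cube into tubes of width $L_0$ along $\hat x$. By (8), this only lowers $\langle\cosh hQL\rangle$.

In one tube, chaining (16) gives $G(l,r)\ge\mathrm{const}\cdot e^{-h'L}$. By (9), the normalizing sum over $Q$ stays bounded as $L\to\infty$. The tubes are independent, so

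$$\ln\langle\cosh hQL\rangle\ge\lfloor L/L_0\rfloor^2\,\big[(h-h')L-\mathrm{const}\big].$$

The gain in free energy is extensive. By convexity in $h$, the flux density is positive. The threshold is therefore $h=m$. ∎

***Cosine $XY$ Model.*** The bound (19) holds in every $d\ge3$, and otherwise the dimension enters (I) and (II) only through the counting of sites. They therefore hold for all $d\ge3$, with $1/(25d+1)$ in place of $1/76$. They also hold for the weight $P(t)=e^{Jt}$, at and above the ordering temperature, after the following four replacements.

1. An increment $s$ now means $J\to Je^{-s}$, and $\langle n_e^2\rangle$ becomes $J_eG(x,y)$. The monotonicity statements follow from (6). Lemma 3 follows from the bound on $d_2$, without removing $e$.

2. Lemma 2 is the expansion of Ref. 16. A site that the walk leaves $k$ times has its spin shortened to a length $r$, with density proportional to $r(1-r^2)^{k-1}$. So $r\le1/2$ has probability at least $1/4$. Used at the initial site of each $e_k$, this replaces (11).

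3. Ginibre's duplication of the angles gives a positive form on the functions $\sin(p\cdot\theta)$. Its Schwarz inequality reads
$$[\tilde G(p)G(q)-G(p)\tilde G(q)]^2\le(\tilde G-G)(p+q)\,\cdot\,(\tilde G-G)(p-q).$$
With $p=\delta_0-\delta_z$ and $q=\delta_0-\delta_{z+\hat\mu}$, this replaces (10) in Step 2, one whole edge at a time.

4. In the proof of (18), $e^{-bn^2}$ becomes the Bessel function $I_n(J)$. The matrix elements of $A_i$ then grow like $|n|^{1/2}$, so $\|A_i\Psi\|$ remains bounded.

***Layered Superconductor (Film).*** Return to the FZS, now with $N$ layers and any finite $\gamma$. Constants may depend on $N$, and $\beta_c$ denotes the film's own threshold, which is positive.$^{11}$ By (16), the parallel tension is the same in every layer. The proof of (III) uses reflections only along the layers, so it applies unchanged. No factorization in the limit $\gamma\to\infty$ is needed.

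The film also has a better exponent. The quantity $\mathcal R$ in (9) is an electrical resistance, and shorting the layers together lowers it. For $\beta\ge\beta_c$ this gives the McBryan–Spencer bound$^{21}$ $g(x)\le C|x|^{-\eta_0}$, with $\eta_0=\beta_c/\pi N$. We must have $\eta_0\le1$, since otherwise the Simon inequality would make $m(\beta_c)$ positive.

By (18), this bound improves to $g(x)\le C|x|^{-\eta_0}e^{-m|x|/2}$. Hence $\chi\le Cm^{\eta_0-2}$. Combining this with $\chi^{-1}\le C(\beta-\beta_c)$, we find

$$H_{c1}^\parallel\le\mathrm{const}\cdot(T_c-T)^{1/(2-\eta_0)}.\tag{23}$$

Equation (9) likewise makes $M_L$ decay as a power at every $\beta>0$. The proof of (II) then excludes a latent heat at all temperatures, in line with what is known for a single plane of rotators.$^{15}$ Equation (23) is consistent with the inflection point predicted in Ref. 1, but does not establish it.

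***High-Temperature Superconductors.*** Reference 1 models the oxide superconductors by the FZS with $\gamma$ between about 10 and 100. The theorem covers this whole range. Within the model, no anisotropy produces a latent heat or a jump of $H_{c1}$ at the zero-field transition, and no bundle of flux lines enters below the single-line threshold. Any such observation would have to come from effects that the frozen limit omits, such as amplitude fluctuations or interactions beyond one lattice spacing.

In summary, we have proved that the transition of the bulk frozen superconductor is continuous at every anisotropy, with power-law control of the energy and of the monopole amplitude. The same argument proves continuity for the $XY$ model in all $d\ge3$. Our exponents are bounds, and those in (3) and (4) are far from the expected values. We have not proved $\nu\cong2/3$, a power-law lower bound on the tension, or the equality $\beta_m=\beta_c$.
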